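\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Pcp}{\mathbb P_{\textsc{cp}}}
\newcommand{\Ecp}{\mathbb E_{\textsc{cp}}}
\newcommand{\I}{\mathcal I}
\newcommand{\A}{\mathcal A}
\newcommand{\En}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A sharp extinction criterion for the contact process in a random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

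\begin{abstract}
Give the sites of $\Z^d$, $d\ge2$, i.i.d.\ recovery rates $\delta_x\in(0,1]$. Klein \cite{Klein} showed that the contact process dies out at small infection rates if $w=\log(1/\delta_0)$ has a finite moment of order roughly $4d^2$, while a tail heavier than $t^{-d}$ forces survival at every rate. We close this gap: the critical infection rate is positive if and only if
$\int_1^\infty (t^d\,\P(w>t))^{2/(d+1)}\,dt/t<\infty$.
In particular, a moment of any order larger than $d$ suffices, and a moment of order $d$ does not. We also show that the same condition is necessary and sufficient for the linear growth of greedy lattice animals.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The contact process in a random environment describes an epidemic in a population whose members do not all recover equally fast. Let $d\ge2$, and let $(\delta_x)_{x\in\Z^d}$ be i.i.d.\ random variables in $(0,1]$, which are sampled once and then held fixed. Given these and a parameter $\lambda>0$, the set $X_t\subset\Z^d$ of infected sites evolves as follows.
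\begin{itemize}
\item An infected site $x$ recovers at rate $\delta_x$.
\item An infected site transmits the infection to each neighbor at rate $\lambda$.
\end{itemize}
Start from $X_0=\{0\}$, let $\tau$ be the first time at which $X_t$ is empty, and set
\[
\lambda_c=\inf\{\lambda:\ \tau=\infty\text{ with positive probability, given }(\delta_x)\}.
\]
This value does not depend on the starting site, so by ergodicity it is almost surely a constant. It is positive when $\delta_x\equiv1$ \cite{Harris}. When $\delta_0$ can be arbitrarily small, however, there are sites that hold the infection for a very long time, and they may relay it to infinity at every $\lambda>0$. The basic problem is to decide for which laws this happens. The relevant quantity is the \emph{weight} $w_x=\log(1/\delta_x)$, and we write $w$ for $w_0$.

On $\Z$, the model was studied by Bramson, Durrett and Schonmann \cite{BDS} and by Liggett \cite{Lig91,Lig92}. There, $\E w<\infty$ implies $\lambda_c>0$, while Newman and Volchan \cite{NV} proved that $\lambda_c=0$ if $t\,\P(w>t)\to\infty$. Much less is known in higher dimensions. By a multiscale analysis, Klein \cite{Klein} proved that $\lambda_c>0$ if
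\begin{equation}\label{eq:klein}
\E w^\alpha<\infty\quad\text{for some}\quad \alpha>2d^2\Big(1+\sqrt{1+\tfrac1d}+\tfrac1{2d}\Big).
\end{equation}
In the other direction, the condition $t^d\,\P(w>t)\to\infty$ forces survival at all rates. This mechanism goes back to the work of Aizenman, Klein and Newman \cite{AKN} on continuum percolation. In the plane, these results leave open all tail exponents between $2$ and about $19.8$. To our knowledge, the gap has not been closed in any dimension $d\ge 2$.

The analogous question for disorder in the graph is better understood. On Galton-Watson trees, Huang and Durrett \cite{HD} and Bhamidi, Nam, Nguyen and Sly \cite{BNNS} showed that there is an extinction phase exactly when the offspring law has an exponential moment, and Nam, Nguyen and Sly \cite{NNS} located the threshold asymptotically for large, concentrated degrees. See also \cite{MS} for some random graphs in Euclidean space, and \cite{JLM} for a recent sufficient condition for a vanishing threshold. We adapt the excursion method of \cite{BNNS,NNS} to the lattice, and our main result is an exact criterion. For a nonnegative random variable $w$, define
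\begin{equation}\label{eq:I}
\I(w):=\int_1^\infty\big(t^d\,\P(w>t)\big)^{\frac2{d+1}}\,\frac{dt}t .
\end{equation}

\begin{theorem}\label{thm:main}
Let $d\ge2$, let $(\delta_x)_{x\in\Z^d}$ be i.i.d.\ in $(0,1]$, and let $w=\log(1/\delta_0)$. Then $\lambda_c>0$ if and only if $\I(w)<\infty$.
\end{theorem}

\begin{remark}
The integral is finite if $\E w^\alpha<\infty$ for some $\alpha>d$. If $\P(w>t)\asymp t^{-d}(\log t)^{-a}$, then $\lambda_c>0$ exactly when $a>(d+1)/2$. For $1<a\le(d+1)/2$, the process therefore survives at every rate although $\E w^d<\infty$.
\end{remark}

Klein's theorem also allows unbounded recovery rates and random infection rates. The extinction half of Theorem \ref{thm:main} holds in that generality.

\begin{theorem}\label{thm:ext}
Let $d\ge2$. Let $(\delta_x)$ be i.i.d.\ positive random variables on the sites of $\Z^d$, let $(J_e)$ be i.i.d.\ positive random variables on its edges, and let the infection cross the edge $e$ at rate $\lambda J_e$. Suppose that $\I(\log^+(1/\delta_0))$ and $\I(\log^+J_e)$ are finite. Then there is a constant $\lambda_0>0$ such that, for almost every environment, $\tau$ has finite mean for all $\lambda<\lambda_0$.
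\end{theorem}

Behind these results is a question about the environment alone. An \emph{animal} is a finite connected subset of $\Z^d$ that contains the origin. Given i.i.d.\ weights $w_x\in[0,\infty)$, let
\[
G_n:=\max\Big\{\sum_{x\in A}w_x:\ A\text{ is an animal with }n\text{ sites}\Big\}.
\]
Cox, Gandolfi, Griffin and Kesten \cite{CGGK} showed that $G_n=O(n)$ almost surely if $\E\, w^d(\log^+w)^{d+\ep}<\infty$, and that $\E w^d<\infty$ is necessary. Martin \cite{Martin} weakened the sufficient condition to $\int_0^\infty\P(w>t)^{1/d}dt<\infty$. More recently, Ganguly, Ginsburg and Nam \cite{GGN} showed that a second moment does not suffice in the plane, even for directed paths. The next theorem gives the exact condition.

\begin{theorem}\label{thm:animals}
Let $d\ge2$. If $\I(w)<\infty$, then there is a constant $M<\infty$ such that $\limsup_n G_n/n\le M$ almost surely. If $\I(w)=\infty$, then $\limsup_nG_n/n=\infty$ almost surely.
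\end{theorem}

\begin{remark}
For $d=1$, the condition $\I(w)<\infty$ reads $\E w<\infty$. Our proof of survival needs a second dimension, and we make no claim about that case. Nor do we treat the unoriented percolation model that is also covered by \cite{Klein}.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{The graphical representation}
We build the process from independent Poisson processes in the usual way (see \cite{LigBook}). Each site $x$ carries \emph{recovery marks} at rate $\delta_x$, and each direction of an edge $e$ carries \emph{arrows} at rate $\lambda J_e$. Outside Theorem \ref{thm:ext} and Section \ref{sec:exc}, we take $J_e\equiv1$. An \emph{infection path} moves forward in time, makes finitely many jumps along arrows, and meets no recovery mark. Then $X_t$ is the set of sites $y$ such that some infection path joins $(0,0)$ to $(y,t)$. Deleting recovery marks can only create paths, so the process is decreasing in each $\delta_x$.

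\subsection{Dependent oriented percolation}
Let $\mathbb L=\{(n,k)\in\Z^2:0\le k\le n\}$, with edges directed from $(n,k)$ to $(n+1,k)$ and to $(n+1,k+1)$. The following statement combines the domination theorem of Liggett, Schonmann and Stacey \cite{LSS} with the fact that independent oriented site percolation has a supercritical phase.

\begin{lemma}\label{lem:op}
There is an absolute constant $\ep_0>0$ with the following property. Suppose that each site of $\mathbb L$ is open with probability at least $1-\ep_0$, and that its state is independent of the family of states at $\ell^\infty$-distance more than $10$ from it. Then, with positive probability, there is an infinite directed path of open sites starting at $(0,0)$.
\end{lemma}

\subsection{Notations}
We write $\P$ and $\E$ for the law of the environment, and $\Pcp$ and $\Ecp$ for the law of the process in a fixed environment. The Euclidean norm is $|\cdot|$, and the set of animals is $\A$. The letter $C$ denotes constants that depend only on $d$. Since $t\mapsto\P(w>t)$ is monotone, for every $K>1$ we have
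\begin{equation}\label{eq:series}
\I(w)<\infty\quad\Longleftrightarrow\quad\sum_{k\ge0}\big(K^{kd}\,\P(w>K^k)\big)^{\frac2{d+1}}<\infty,
\end{equation}
and the same holds with $\P(w\ge K^k)$ in the series.

\section{Main concepts and ideas}\label{sec:ideas}

\subsection{The root-added process and extinction}
On a tree, the method of \cite{BNNS,NNS} attaches a permanently infected parent to the root, and ignores recoveries at the root while anything below it is infected. The mean length of an excursion from the empty state can then be read off from a stationary distribution. This gives the recursion $S(T)\le\prod_i(1+\lambda S(T_i))$, where the $T_i$ are the subtrees of the children of the root. When it is unrolled, it becomes a sum over the rooted subtrees of $T$.

The recursion needs a tree, but its unrolled form does not. On $\Z^d$ we ignore every recovery that would cut part of the infected set off from the origin. After a harmless increase of the infection rates, the chain is reversible, and its mean excursion time is a sum over animals. Reversible growth processes of this kind appear in the work of Liggett \cite{Lig91} on $\Z$ and of Puha \cite{Puha} on trees. For us, the point is that each slow site enters each term of the sum only once. Extinction thus follows from $G_n=O(n)$.

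\subsection{The exponent \texorpdfstring{$2/(d+1)$}{2/(d+1)}}\label{subsec:heur}
Here is the heuristic behind \eqref{eq:I}. Suppose that sites of weight $W$ have density $q$. A path that may stray a distance $h$ from a straight segment of length $\ell$ can visit one of them if $q\ell h^{d-1}\approx1$. The detour adds about $h^2/\ell$ to its length, which is worthwhile as long as $h^2/\ell\lesssim W$. These two relations give a gain of
\[
W/\ell\approx(W^dq)^{\frac2{d+1}}
\]
per unit length. Detours at different scales can be superposed, so the gains add up. Such a multiscale construction was used in \cite{GGN} to bound last passage times from below.

To show that no animal does better, we trace it by a closed walk and expand the velocity of the walk in the Haar basis. By Parseval's identity, the detours at all scales share a single budget. This use of a square function is familiar from Jones's traveling salesman theorem \cite{Jones}. For each $W$ we then encode the walk so that, apart from an overhead proportional to the gain above, only detours that cost more than $W$ are charged.

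\subsection{A recursion for quenched crossing probabilities}
For survival we borrow a second idea from \cite{NNS}: average over the process first, and then control the fluctuations of the resulting function of the environment by induction. Our function is the probability $p(x,y)$ that the infection crosses from $x$ to $y$, and the induction is on the size of the weights that it may use. A site of weight $W$ makes $e^{W/2}$ independent attempts at a crossing. We show that adding such sites lowers the exponential growth rate of a small negative moment of $p(x,y)$ by a multiple of the gain above. The step can fail only if these sites already infect one another with ease, and in that case the process survives. If $\I(w)=\infty$, it must eventually fail.

\subsection{Organization of the article}
Section \ref{sec:exc} bounds the survival time by a sum over animals. Section \ref{sec:animals} proves the first half of Theorem \ref{thm:animals}. Section \ref{sec:surv} proves survival when $\I(w)=\infty$, and the three theorems are deduced at its end.

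\section{Excursion times and lattice animals}\label{sec:exc}

In this section, the rates $\delta_x$ and $J_e$ are arbitrary fixed positive numbers. Let $\beta_x:=\lambda\sum_{e\ni x}J_e$ be the total rate of the arrows that point to $x$.

\begin{proposition}\label{prop:kac}
We have
\[
\Ecp\,\tau\le\frac1{\beta_0}\sum_{A\in\A}\ \prod_{x\in A}\frac{\beta_x}{\delta_x}.
\]
\end{proposition}

\begin{proof}
Let $\Lambda$ be a finite box that contains the origin, and let $\A_\Lambda$ be the set of animals in $\Lambda$. Define a chain $(Y_t)$ on $\A_\Lambda\cup\{\varnothing\}$ by two rules.
\begin{itemize}
\item When an arrow points to $x$, add $x$ to $Y_t$, provided that the result is in the state space. This is done whether or not the tail of the arrow is in $Y_t$.
\item When there is a recovery mark at $x$, remove $x$ from $Y_t$, provided that the result is in the state space.
\end{itemize}
The move $\varnothing\to\{0\}$ plays the role of the added parent. Every animal can be reduced to $\{0\}$ by deleting leaves of a spanning tree, so the chain is irreducible. Whenever $x\notin A$ and both $A$ and $A\cup\{x\}$ are states, the rates between them are $\beta_x$ and $\delta_x$. Hence the chain is reversible, with stationary law $\pi(A)\propto\prod_{x\in A}\beta_x/\delta_x$.

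Let $S$ be the mean time for $(Y_t)$ to go from $\{0\}$ to $\varnothing$. The chain alternates between stays at $\varnothing$, of mean length $1/\beta_0$, and excursions of mean length $S$. Therefore $1/\pi(\varnothing)=1+\beta_0S$, that is,
\[
S=\frac1{\beta_0}\sum_{A\in\A_\Lambda}\prod_{x\in A}\frac{\beta_x}{\delta_x}.
\]

Let $(X^\Lambda_t)$ be the contact process defined by the infection paths in $\Lambda$, and start both processes from $\{0\}$. A site that becomes infected in $X^\Lambda_t$ has an infected neighbor, so it may be added to any animal that contains $X^\Lambda_{t-}$. A site leaves $Y_t$ only at one of its recovery marks. Thus $X_t^\Lambda\subset Y_t$ for all $t$, and the extinction time $\tau_\Lambda$ of $(X_t^\Lambda)$ has mean at most $S$. Every infection path lies in some box, so $\tau_\Lambda\uparrow\tau$ as $\Lambda\uparrow\Z^d$. Monotone convergence finishes the proof.
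\end{proof}

An animal with $n$ sites is the range of a closed walk of $2(n-1)$ steps from the origin, obtained by going around a spanning tree. So there are at most $(2d)^{2n}$ such animals, and we obtain the following consequence.

\begin{corollary}\label{cor:kac}
Suppose that $\sum_{x\in A}\log\big(\delta_x^{-1}\sum_{e\ni x}J_e\big)\le M|A|$ for all but finitely many animals $A$. Then $\Ecp\,\tau<\infty$ for all $\lambda<e^{-M}/(4d^2)$.
\end{corollary}

\section{Linear growth of greedy animals}\label{sec:animals}

The aim of this section is to prove the following half of Theorem \ref{thm:animals}.

\begin{proposition}\label{prop:linear}
If $\I(w)<\infty$, then there is a constant $M<\infty$ such that $\limsup_nG_n/n\le M$ almost surely.
\end{proposition}

\subsection{Deterministic estimates on tours}
Let $L\ge2$ be a power of two. A \emph{tour} of duration $L$ is a sequence $\gamma(0),\dots,\gamma(L)$ in $\Z^d$ with $\gamma(0)=\gamma(L)=0$, in which consecutive terms are equal or adjacent. We extend it linearly to $[0,L]$. Every animal with at most $L/2$ sites is the range of a tour.

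Below, $I=[a,b]$ runs over the dyadic subintervals of $[0,L]$ of length $|I|\ge2$. The \emph{displacement} and the \emph{energy} of $\gamma$ on $I$ are
\[
D(I):=\gamma\Big(\frac{a+b}2\Big)-\frac{\gamma(a)+\gamma(b)}2,\qquad \En(I):=\frac{|D(I)|^2}{|I|}.
\]
Let $f_I$ be the tent function of height one on $I$. Then
\begin{equation}\label{eq:schauder}
\gamma(t)=\sum_ID(I)f_I(t).
\end{equation}
The derivatives $f_I'$ are orthogonal in $L^2[0,L]$, with squared norms $4/|I|$. Since $|\gamma'|\le1$, it follows that
\begin{equation}\label{eq:parseval}
4\sum_I\En(I)=\int_0^L|\gamma'(t)|^2\,dt\le L .
\end{equation}

The next lemma is the main tool of the section. Its proof is postponed to Section \ref{subsec:coding}.

\begin{lemma}\label{lem:coding}
Let $W\ge1$, let $\ell\ge W$ be a power of two, and let $h=\sqrt{W\ell}$. The tours of duration $L$ can be partitioned into classes, and each class can be given a number $H\ge0$, so that the following hold.
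\begin{enumerate}
\item[(i)] The sum of $e^{-H}$ over all classes is at most $1$.
\item[(ii)] If $\gamma$ and $\tilde\gamma$ are in the same class, then $\|\gamma(t)-\tilde\gamma(t)\|_\infty\le24h$ for all $t$.
\item[(iii)] The number $H(\gamma)$ given to the class of a tour $\gamma$ satisfies
\[
H(\gamma)\le C\,\frac L\ell+C\sum_{I:\,\En(I)\ge W}\sqrt{\En(I)/W}.
\]
\end{enumerate}
\end{lemma}

\subsection{Tail estimate for the weight of a tour}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Set
\[
W_k=2^k,\qquad q_k=\P(w>W_k),\qquad \theta=\frac2{d+1}<1,\qquad b_k=(W_k^dq_k)^\theta .
\]
By \eqref{eq:series}, $\sum_kb_k<\infty$. Choose $k_0\ge0$ so that $b_k\le1$ for all $k\ge k_0$. Call $x$ a \emph{$k$-site} if $w_x>W_k$, and let $N_k(\gamma)$ be the number of distinct $k$-sites that a tour $\gamma$ visits. If $\gamma$ has duration $L$ and its range is the animal $A$, then
\begin{equation}\label{eq:layers}
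\sum_{x\in A}w_x\le W_{k_0}L+\sum_{k\ge k_0}W_kN_k(\gamma).
\end{equation}
We may ignore the $k$ with $q_k=0$.

Fix $k\ge k_0$ and $L=2^m$ with $m\ge\max(k,1)$. Let $\ell_k$ be the power of two in $[W_k/b_k,\,2W_k/b_k)$. Apply Lemma \ref{lem:coding} with $W_k$, $\ell_k$ and $h_k=\sqrt{W_k\ell_k}\ge1$, and write $H_k$ for the resulting function.

We claim that the tours in one class visit at most $CLh_k^{d-1}$ sites altogether. If $h_k>L$, this holds because every tour stays in $[-L,L]^d$. If $h_k\le L$, cut one tour of the class into at most $2L/h_k$ pieces of diameter at most $h_k$, and use (ii).

So the number $Z$ of $k$-sites visited by the class is binomial, with mean at most $\mu_k:=CLh_k^{d-1}q_k$. Hence $\E e^Z\le e^{2\mu_k}$. Let $s_k=\sqrt{L/W_k}\ge1$, and let $\mathcal B_{k,m}$ be the event that some tour of duration $L$ has
\[
N_k(\gamma)\ge2\mu_k+H_k(\gamma)+s_k .
\]
Markov's inequality and (i) give $\P(\mathcal B_{k,m})\le e^{-s_k}$. On the other hand, $\mathcal B_{k,m}$ requires a $k$-site in $[-L,L]^d$, so $\P(\mathcal B_{k,m})\le CL^dq_k=Cs_k^{2d}W_k^dq_k$. Interpolating between the two bounds,
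\[
\P(\mathcal B_{k,m})\le C\,e^{-(1-\theta)s_k}s_k^{2d\theta}\,b_k,\qquad s_k=2^{(m-k)/2}.
\]
This is summable over all pairs $m\ge k\ge k_0$. Moreover, the probability that $[-2^m,2^m]^d$ contains an $m$-site is at most $Cb_m^{1/\theta}$, which is summable in $m$. By the Borel-Cantelli lemma, almost surely the following holds for all large $m$ and all tours of duration $L=2^m$:
\begin{equation}\label{eq:sumk}
\sum_{k\ge k_0}W_kN_k(\gamma)\le\sum_{k=k_0}^mW_k\big(2\mu_k+H_k(\gamma)+s_k\big).
\end{equation}

We bound the three terms on the right. First, $h_k\le\sqrt2\,W_kb_k^{-1/2}$, so
\[
W_k\mu_k\le CL\,W_k^dq_k\,b_k^{-(d-1)/2}=CLb_k .
\]
Second, $\sum_{k\le m}W_ks_k=\sum_{k\le m}\sqrt{LW_k}\le CL$. Third, by (iii) and \eqref{eq:parseval},
\[
\sum_{k=k_0}^m W_kH_k(\gamma)\le CL\sum_kb_k+C\sum_I\sqrt{\En(I)}\sum_{k:\,W_k\le\En(I)}\sqrt{W_k}\le CL\sum_kb_k+CL .
\]
Given $n$, take the power of two $L$ in $[2n,4n)$. Then \eqref{eq:layers} and \eqref{eq:sumk} yield
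\[
G_n\le C\Big(W_{k_0}+\sum_kb_k\Big)n
\]
for all large $n$.
\end{proof}

\subsection{Proof of the coding lemma}\label{subsec:coding}

\begin{proof}[Proof of Lemma \ref{lem:coding}]
For a dyadic interval $I$, define $j=j(I)\in\Z$ by $|I|=2^j\ell$, and let $r_j=2^{-|j|/4}h$. Let $z(I)\in\Z^d$ be obtained from $D(I)/r_j$ by rounding each coordinate toward zero. Two tours belong to the same class if they have the same $z(I)$ for all $I$.

For two such tours, the displacements on $I$ differ by at most $2r_j$ in each coordinate. At any time $t$, at most one tent function of each width is nonzero. So (ii) follows from \eqref{eq:schauder} and $2\sum_{j\in\Z}2^{-|j|/4}\le24$.

Let $\varphi$ be the probability measure on $\Z^d$ proportional to $(1+|z|)^{-d-1}$. Define the probability measures
\[
\varphi_j(z)=\begin{cases}\varphi(z),&j\ge0,\\ (1-4^j)\one_{\{z=0\}}+4^j\varphi(z),&j<0,\end{cases}
\]
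and set $H=-\sum_I\log\varphi_{j(I)}(z(I))$. Then $e^{-H}$ is the mass of $(z(I))_I$ under a product probability measure, which proves (i).

For (iii), note that there are at most $2^{-j}L/\ell$ intervals with $j(I)=j$, and that
\begin{equation}\label{eq:z}
|z(I)|\le\frac{|D(I)|}{r_j}=2^{j/2+|j|/4}\sqrt{\En(I)/W}.
\end{equation}
We distinguish three kinds of intervals.
\begin{itemize}
\item If $j\ge0$, then by \eqref{eq:z} the contribution of $I$ to $H$ is at most
\[
C(1+j)+C\sqrt{\En(I)/W}\,\one_{\{\En(I)\ge W\}}.
\]
The terms $C(1+j)$ add up to at most $CL/\ell$.
\item If $j<0$ and $z(I)=0$, the contribution is at most $2\cdot4^j$. These terms add up to at most $2L/\ell$.
\item If $j<0$ and $z(I)\ne0$, then \eqref{eq:z} gives both $2^{|j|/4}\le\sqrt{\En(I)/W}$ and $|z(I)|\le\sqrt{\En(I)/W}$. In particular $\En(I)\ge W$, and the contribution is at most
\[
C\big(|j|+\log(1+|z(I)|)\big)\le C\sqrt{\En(I)/W}.
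\]
\end{itemize}
Summing over $I$ proves (iii).
\end{proof}

\section{Survival at every infection rate}\label{sec:surv}

Throughout this section, $\delta_x\le1$ and $J_e\equiv1$. We prove the following statement.

\begin{proposition}\label{prop:surv}
If $\I(w)=\infty$, then $\lambda_c\le\lambda$ for every $\lambda\in(0,1]$.
\end{proposition}

Fix $\lambda\in(0,1]$ and let $\kappa:=2d\log(4/\lambda)$. Write points as $x=(x_1,x_\perp)$ with $x_\perp\in\Z^{d-1}$. For $x_1<y_1$, set
\[
\Delta(x,y):=y_1-x_1,\qquad Q(x,y):=\frac{|y_\perp-x_\perp|^2}{\Delta(x,y)} .
\]

\subsection{Deterministic inequalities for crossing probabilities}

\begin{definition}[Crossing probability]
Let $x_1<y_1$ and $\rho\ge2$. The \emph{$\rho$-tube} from $x$ to $y$ is the set of sites $u$ with $x_1\le u_1<y_1$ that are within $\ell^\infty$-distance $\rho$ of the line segment $[x,y]$. We denote by $p(x,y;\rho,t)$ the $\Pcp$-probability that some infection path from $(x,0)$ reaches $y$ by time $t$, and stays in this tube until its last jump.
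\end{definition}

This quantity depends only on the recovery rates in the tube. It is decreasing in these rates, and increasing in $\rho$ and $t$.

\begin{lemma}\label{lem:det}
The following hold in every environment.
\begin{enumerate}
\item[(a)] $p(x,y;2,\|y-x\|_1)\ge\exp\big(-\frac\kappa2(\Delta(x,y)+Q(x,y))\big)$.
\item[(b)] Let $x=u^0,u^1,\dots,u^{N+1}=y$ have strictly increasing first coordinates and lie within $\ell^\infty$-distance $h$ of $[x,y]$. Then
\[
p\big(x,y;\rho+h,(N+1)t\big)\ge\prod_{i=0}^Np(u^i,u^{i+1};\rho,t).
\]
\item[(c)] If $W\ge4$, $\delta_x\le e^{-W}$ and $t\le e^{W/4}$, then
\[
p(x,y;\rho,e^W)\ge\tfrac15\min\big\{1,\ e^{W/2}p(x,y;\rho,t)\big\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $y'=y-(1,0,\dots,0)$. Take a shortest lattice path from $x$ to $y'$ that stays within $\ell^\infty$-distance $1$ of $[x,y']$, and append the step to $y$. At each site of this path, the arrow to the next site comes within unit time, and before a recovery mark, with probability at least
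\[
\frac\lambda{1+\lambda}(1-e^{-1-\lambda})\ge\frac\lambda4 .
\]
The number of steps is $\|y-x\|_1\le\Delta+\frac{\sqrt d}2(\Delta+Q)\le d(\Delta+Q)$, which gives (a).

For (b), apply the strong Markov property at the successive arrival times. The $\rho$-tubes of the pieces lie in the $(\rho+h)$-tube from $x$ to $y$, because the $h$-neighborhood of $[x,y]$ is convex.

For (c), condition on the event that $x$ has no recovery mark in $[0,e^W]$, which has probability at least $1/e$. This time interval contains at least $e^{W/2}$ disjoint windows of length $t$. Under the conditioning, crossings from $x$ to $y$ occur in these windows independently, each with probability at least $p=p(x,y;\rho,t)$. Finally, $e^{-1}(1-\exp(-e^{W/2}p))\ge\frac15\min\{1,e^{W/2}p\}$.
\end{proof}

\subsection{Choice of scales}\label{subsec:scales}
With $\ep_0$ as in Lemma \ref{lem:op}, fix $\sigma\ge1000$ such that $5e^{-\sigma/8}\le\ep_0$, and let
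\[
\Gamma=\max\{\sigma,\ 8000d\kappa\},\qquad K=\max\{2000,\ 4^{d+1}\}.
\]
In particular,
\begin{equation}\label{eq:small}
\frac{4d\kappa}\Gamma+\frac1K\le\frac1{1000}.
\end{equation}
Fix also $W_*\ge\max\{\sigma,K\}$ so large that, for all $W\ge W_*$,
\begin{equation}\label{eq:Wlarge}
48d\,\Gamma W^2e^{W/K}\le e^{W/4},\qquad 2e^{-W/4}+(1-e^{-W/4})^{\lfloor e^{W/2}\rfloor}\le\ep_0 .
\end{equation}

\begin{lemma}\label{lem:scales}
Suppose that $\I(w)=\infty$. Then there are numbers $W_*\le W_1<W_2<\cdots$ and $q_1\ge q_2\ge\cdots>0$ such that, with $b_j:=(W_j^dq_j)^{2/(d+1)}$,
\[
W_{j+1}\ge KW_j,\qquad\sum_{i\ge j}q_i\le\P(w\ge W_j),\qquad \frac1{W_j}\le b_j\le1,\qquad\sum_jb_j=\infty .
\]
\end{lemma}

\begin{proof}
Let $F_i=\P(w\ge K^i)$ and $a_i=(K^{id}F_i)^{2/(d+1)}$, so that $\sum_i a_i=\infty$ by \eqref{eq:series}. Retain the indices $i$ with $F_{i+1}\le F_i/2$. There are infinitely many of them, since $0<F_i\to0$. If $i$ is not retained, then $a_{i+1}\ge2a_i$. So the sum of $a_i$ over a run of indices that are not retained is at most the next retained term, and the sum over retained indices diverges.

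To a retained index $i$, associate $W=K^i$ and $q=\min\{F_i/2,\,K^{-id}\}\le F_i-F_{i+1}$. The corresponding $b$ lies between $\min\{a_i/2,1\}$ and $1$. Finally, discard the indices for which $W<W_*$ or $b<1/W$. This removes only a finite amount from the sum of the $b$'s.
\end{proof}

Let $(\xi^j_x)_{j\ge1,\,x\in\Z^d}$ be independent Bernoulli variables with $\P(\xi_x^j=1)=q_j$. We call $\xi^j$ the $j$-th \emph{layer}, and say that $x$ is \emph{marked} in this layer if $\xi^j_x=1$. Define the environments
\[
\delta^0_x:=1,\qquad\delta^j_x:=\exp\Big(-\max_{i\le j}W_i\xi_x^i\Big).
\]
By Lemma \ref{lem:scales}, the variable $\max_{i\le j}W_i\xi^i_x$ is stochastically smaller than $w$. So for each $j$ we may couple $\delta^j$ with the true environment in such a way that $\delta_x\le\delta_x^j$ for all $x$.

Following the heuristic of Section \ref{subsec:heur}, let
\[
h_j:=\big\lceil(W_j/q_j)^{\frac1{d+1}}\big\rceil=\big\lceil W_jb_j^{-1/2}\big\rceil,\qquad \ell_j:=\big\lceil\Gamma h_j^2/W_j\big\rceil .
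\]
Using Lemma \ref{lem:scales} and $K\ge4^{d+1}$, we see that
\begin{equation}\label{eq:geom}
h_{j+1}\ge2h_j,\qquad W_j\le h_j\le\ell_j\le\frac{8\Gamma W_j}{b_j}\le8\Gamma W_j^2,\qquad \frac{h_j^2}{\ell_j}\le\frac{W_j}\Gamma,\qquad q_j\ell_jh_j^{d-1}\ge\Gamma .
\end{equation}
Set $W_0=1$, $s_j=\sigma/W_j$ and $\rho_j=2+h_1+\dots+h_j$. For $j\ge0$, define
\[
p_j(x,y):=p\big(x,y;\rho_j,\,e^{W_j}\|y-x\|_1\big),\quad\text{computed in the environment }\delta^j .
\]
Note that $p_j\ge p_{j-1}$. By \eqref{eq:Wlarge} and \eqref{eq:geom}, the time allowed in $p_{j-1}(x,y)$ satisfies
\begin{equation}\label{eq:time}
e^{W_{j-1}}\|y-x\|_1\le e^{W_j/4}\qquad\text{whenever }\|y-x\|_\infty\le6\ell_j .
\end{equation}

\subsection{Recursive moment estimate}
Define $m_0:=\kappa$ and $m_j:=m_{j-1}-W_j/(500\ell_j)$. We say that $(\mathrm H_j)$ holds if, for all $x$ and $y$ with $x_1<y_1$,
\[
\E\big[p_j(x,y)^{-s_j}\big]\le\exp\Big(s_j\big(m_j\Delta(x,y)+\kappa Q(x,y)+W_j\big)\Big).
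\]
By Jensen's inequality, this bound then also holds with any $s\in(0,s_j]$ in place of $s_j$. Lemma \ref{lem:det}(a) shows that $(\mathrm H_0)$ holds.

\begin{proposition}\label{prop:step}
Let $j\ge1$. If $(\mathrm H_{j-1})$ holds and $m_{j-1}\ell_j>W_j/100$, then $(\mathrm H_j)$ holds.
\end{proposition}

\begin{proof}
We drop the index $j$ from $W,\ell,h,s$, and write $m=m_{j-1}$, $\Delta=\Delta(x,y)$ and $Q=Q(x,y)$. The hypothesis gives $m_j>0$. There are three cases.

\smallskip\noindent\textbf{Case 1.} $Q\ge\Delta$. Lemma \ref{lem:det}(a) gives $p_j(x,y)\ge e^{-\kappa Q}$, which is enough.

\smallskip\noindent\textbf{Case 2.} $\Delta<3\ell$. Here $(m-m_j)\Delta+W_{j-1}\le W$, so the bound follows from $p_j\ge p_{j-1}$ and $(\mathrm H_{j-1})$.

\smallskip\noindent\textbf{Case 3.} $Q<\Delta$ and $\Delta\ge3\ell$. Let $v=(y_\perp-x_\perp)/\Delta$, so that $|v|<1$. The transversal deviation of a site $u$ from the line through $x$ and $y$ is
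\[
\eta(u):=u_\perp-x_\perp-(u_1-x_1)v .
\]
Let $N=\lfloor(\Delta-\ell)/(2\ell)\rfloor\ge1$, and for $1\le i\le N$ define the disjoint sets
\[
B_i:=\big\{u\in\Z^d:\ (2i-1)\ell\le u_1-x_1<2i\ell,\ \ \|\eta(u)\|_\infty\le h\big\}.
\]
Each has at least $\ell h^{d-1}$ sites. Call $i$ \emph{good} if $B_i$ contains a site marked in layer $j$. These events are independent, and by \eqref{eq:geom} each fails with probability at most $e^{-\Gamma}$. Let $u^i$ be the first marked site of $B_i$ in lexicographic order if $i$ is good, and the first site of $B_i$ otherwise. Put $u^0=x$ and $u^{N+1}=y$.

For $0\le i\le N$, write $\Delta_i$ and $Q_i$ for the values of $\Delta$ and $Q$ at the pair $(u^i,u^{i+1})$. Then $\ell\le\Delta_i\le4\ell$ and $\|u^{i+1}-u^i\|_\infty\le6\ell$. Expand the square in $Q_i$. The cross terms telescope to zero, since $\eta(x)=\eta(y)=0$. Hence
\[
\sum_{i=0}^NQ_i=Q+\sum_{i=0}^N\frac{|\eta(u^{i+1})-\eta(u^i)|^2}{\Delta_i}\le Q+(N+1)\frac{4dW}\Gamma .
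\]
Let $A_i:=m\Delta_i+\kappa Q_i+W_{j-1}$. By \eqref{eq:small} and the hypothesis on $m$,
\begin{equation}\label{eq:Ai}
\sum_{i=0}^NA_i\le m\Delta+\kappa Q+(N+1)\frac W{1000},\qquad A_i\ge\frac W{100}.
\end{equation}

Next, let $P_i=p_{j-1}(u^i,u^{i+1})$, and set
\[
P_i'=\begin{cases}\frac15\min\{1,e^{W/2}P_i\}&\text{if $i\ge1$ is good},\\ P_i&\text{otherwise}.\end{cases}
\]
By \eqref{eq:time} and Lemma \ref{lem:det}(c), we have $p(u^i,u^{i+1};\rho_{j-1},e^W)\ge P'_i$ in the environment $\delta^j$. Since $N+1\le\|y-x\|_1$, Lemma \ref{lem:det}(b) gives
\[
p_j(x,y)\ge\prod_{i=0}^NP_i' .
\]

Now condition on layer $j$, which determines the sites $u^i$. The variables $P_i$ are functions of the lower layers in disjoint slabs, so they are conditionally independent. By $(\mathrm H_{j-1})$, we have $\E[P_i^{-s}\mid\xi^j]\le e^{sA_i}$. If $i$ is good, then using $s\le1$, $sW=\sigma$ and the second part of \eqref{eq:Ai},
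\[
\E\big[(P_i')^{-s}\mid\xi^j\big]\le5\big(1+e^{-\sigma/2}e^{sA_i}\big)\le10e^{-\sigma/100}e^{sA_i}.
\]
Multiply these bounds, apply the first part of \eqref{eq:Ai}, and average over layer $j$. This gives
\[
\E\big[p_j(x,y)^{-s}\big]\le\exp\Big(s\Big(m\Delta+\kappa Q+(N+1)\frac W{1000}\Big)\Big)\big(10e^{-\sigma/100}+e^{-\Gamma}\big)^N .
\]
As $\Gamma\ge\sigma\ge1000$, the last factor is at most $e^{-N\sigma/200}=e^{-sNW/200}$. Since $N\ge\Delta/(2\ell)-3/2$, we conclude that
\[
\frac1s\log\E\big[p_j(x,y)^{-s}\big]\le m\Delta+\kappa Q+\frac W{1000}-\frac{NW}{250}\le\Big(m-\frac W{500\ell}\Big)\Delta+\kappa Q+W .
\]
This is $(\mathrm H_j)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:surv}}
By \eqref{eq:geom} and Lemma \ref{lem:scales}, $\sum_jW_j/\ell_j=\infty$, so $m_j\to-\infty$. Let $j\ge1$ be the first index with
\[
m_{j-1}\ell_j\le W_j/100 .
\]
By Proposition \ref{prop:step} and induction, $(\mathrm H_{j-1})$ holds. We again drop the index $j$ from $W,\ell,h,s$. We apply Lemma \ref{lem:op} twice, first to the environment and then to the process.

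\smallskip\noindent\textbf{Step 1: an infinite chain of slow sites.}
For $(n,k)\in\mathbb L$, consider the box
\[
B(n,k):=[2n\ell,(2n+1)\ell)\times[kh,(k+1)h)\times[0,h)^{d-2}.
\]
Let $u(n,k)$ be its first site marked in layer $j$, or its first site if none is marked. Declare $(n,k)$ open if the following two conditions hold.
\begin{itemize}
\item Each of $B(n,k)$, $B(n+1,k)$ and $B(n+1,k+1)$ contains a marked site.
\item $p_{j-1}\big(u(n,k),u(n+1,k')\big)\ge e^{-W/4}$ for both $k'=k$ and $k'=k+1$.
\end{itemize}
Both pairs of sites have $\ell\le\Delta\le3\ell$ and $Q\le4dh^2/\ell$. So, by \eqref{eq:small} and the choice of $j$,
\[
m_{j-1}\Delta+\kappa Q+W_{j-1}\le\frac{3W}{100}+\frac W{1000}\le\frac W8 .
\]
Condition on layer $j$. By $(\mathrm H_{j-1})$ and Markov's inequality, each of the two lower bounds on $p_{j-1}$ fails with probability at most $e^{-sW/8}=e^{-\sigma/8}$. Thus $(n,k)$ is closed with probability at most $3e^{-\Gamma}+2e^{-\sigma/8}\le\ep_0$.

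By \eqref{eq:geom}, $\rho_{j-1}\le2h$. The state of $(n,k)$ therefore depends only on the layers at sites $u$ with
\[
2n\ell\le u_1<(2n+3)\ell,\qquad (k-2)h\le u_2<(k+4)h,
\]
and Lemma \ref{lem:op} applies. Recall \eqref{eq:time}. With positive probability, the environment $\delta^j$ then contains sites $v^0,v^1,\dots$, with strictly increasing first coordinates, such that for all $k$,
\begin{equation}\label{eq:chain}
\delta^j_{v^k}\le e^{-W},\qquad p\big(v^k,v^{k+1};\rho_{j-1},e^{W/4}\big)\ge e^{-W/4}.
\end{equation}

\smallskip\noindent\textbf{Step 2: survival along the chain.}
Fix an environment that satisfies \eqref{eq:chain}, and let $T=e^{3W/4}$. This time, declare $(n,k)\in\mathbb L$ open if both of the following occur during the time interval $[nT,(n+1)T]$.
\begin{itemize}
\item There is no recovery mark at $v^k$ or at $v^{k+1}$.
\item Some infection path goes from $v^k$ to $v^{k+1}$, staying in the $\rho_{j-1}$-tube until its last jump.
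\end{itemize}
The interval contains $\lfloor e^{W/2}\rfloor$ disjoint windows of length $e^{W/4}$. By \eqref{eq:chain} and \eqref{eq:Wlarge}, the site $(n,k)$ is closed with probability at most $\ep_0$. Its state depends only on the marks at, and the arrows from, sites with first coordinate in $[v^k_1,v^{k+1}_1]$ during this interval. So Lemma \ref{lem:op} applies again.

If $(n,k)$ is open and $v^k$ is infected at time $nT$, then $v^k$ and $v^{k+1}$ are both infected at time $(n+1)T$. Hence the process started from $v^0$ survives with positive probability, and so does the process started from the origin.

The true environment can be coupled to lie below $\delta^j$. Therefore survival at rate $\lambda$ is possible on a set of environments of positive probability. Since $\lambda_c$ is almost surely constant, $\lambda_c\le\lambda$. \qed

\subsection{Finishing the proofs of Theorems \ref{thm:main}, \ref{thm:ext} and \ref{thm:animals}}
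In the setting of Theorem \ref{thm:ext}, we have
\[
\log\Big(\delta_x^{-1}\sum_{e\ni x}J_e\Big)\le\log(2d)+\log^+(1/\delta_x)+\sum_{e\ni x}\log^+J_e .
\]
Apart from the constant, the right side is a sum of $2d+1$ fields indexed by $x$: one for the recovery rates, and one for each direction of the edge. Each of them is an i.i.d.\ field for which $\I$ is finite. By Proposition \ref{prop:linear}, the hypothesis of Corollary \ref{cor:kac} holds almost surely with a deterministic $M$. This proves Theorem \ref{thm:ext}.

Taking $J_e\equiv1$ shows that $\lambda_c>0$ when $\I(w)<\infty$. Proposition \ref{prop:surv} shows that $\lambda_c=0$ otherwise. This proves Theorem \ref{thm:main}.

The first half of Theorem \ref{thm:animals} is Proposition \ref{prop:linear}. For the second, suppose that $\I(w)=\infty$, and consider the contact process with $\delta_x=e^{-w_x}$. In any environment with $\limsup_nG_n/n<\infty$, Corollary \ref{cor:kac} shows that the process dies out for all small $\lambda$. Since $\lambda_c=0$ almost surely, such environments have probability zero. \qed

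\end{document}
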